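\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\B{\mathbb{B}}
\def\KK{\mathbb{K}}
\def\T{\mathcal{T}}
\def\G{\mathcal{G}}
\def\cC{\mathcal{C}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\sH{\mathscr{H}}
\def\fm{\mathfrak{m}}
\def\<{\langle}
\def\>{\rangle}
\def\disc{\operatorname{disc}}
\def\Val{\operatorname{Val}}
\def\res{\operatorname{res}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Homotopy types in analytic families]{Finiteness of homotopy types in non-archimedean analytic families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a proper family of Berkovich spaces of characteristic $0$ over a compact base has only finitely many homotopy types of geometric fibres. The same holds for relatively compact semianalytic sets in partially proper families. For algebraic families this is a theorem of Hrushovski and Loeser. We assume no smoothness, flatness or algebraicity, and the residue characteristic may be positive. The proof uses Weierstrass division over an ultraproduct to make the data polynomial, of bounded degree, in one variable at a time.
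\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent
A proper family of complex analytic spaces over a compact base has only finitely many topological types of fibres; see Verdier \cite{Ve}, and Hardt \cite{Ha} for the semialgebraic case. Over a non-archimedean field the analogous question concerns the spaces of Berkovich \cite{Be1}, who showed in \cite{Be3} that a compact space with a polystable formal model retracts onto a finite complex. Hrushovski and Loeser \cite{HL} obtained such retractions for all semialgebraic subsets of quasi-projective varieties. They also proved that only finitely many homotopy types occur in an \emph{algebraic} family; this is assertion C in the survey \cite{Du2}. Their theory has since led to uniform bounds on Betti numbers \cite{BP} and to retractions compatible with a morphism \cite{We}.

All of this is confined to the algebraic setting, as the introduction of \cite{HL} points out. For \emph{analytic} families there are finiteness theorems for connected components \cite{AS,Po} and for \'etale cohomology \cite{BH}. As far as we know, the finiteness of homotopy types has remained open, even for proper families over a $p$-adic disc. The difficulty is uniformity. A smooth affinoid is algebraizable by Elkik \cite{El}, but this gives no bound on the degrees of the equations as the affinoid degenerates.

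We settle the question for proper families in characteristic $0$. The method comes from the work of Bhardwaj and van den Dries \cite{BD} on analytic Ax-Kochen-Ersov theory. They attach to a valued field $K$ of any rank, with analytic structure, a ring $K\<Y\>$ obtained by specializing parameters in power series. Weierstrass division in this ring makes the analytic structure algebraic in any single variable, so that ordinary valuation theory applies one variable at a time. We use this idea for an ultraproduct of fibres, and apply it to finite covers as well as to functions.

\subsection*{The results in detail}
Let $k$ be a field of characteristic $0$, complete for a nontrivial non-archimedean absolute value. An \emph{analytic space} is a Hausdorff strictly $k$-analytic space. A \emph{geometric point} of $S$ is a point $s\in S(K)$ with $K$ any complete algebraically closed valued extension of $k$. For $X\to S$ and $W\subseteq X$ we then have the $K$-analytic space $X_s$ and the preimage $W_s\subseteq X_s$ of $W$.

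We call $W$ \emph{semianalytic} if it meets each affinoid domain $V$ in a boolean combination of sets $\{|f|\le c|g|\}$ with $f,g\in\cO(V)$ and $c\in\R^{\ge}$. Zariski closed sets are semianalytic, and by the Gerritzen-Grauert theorem so are compact analytic domains. Partial properness is recalled in Section~\ref{global}; it holds for proper morphisms and for projections with open polydiscs as fibres.

\begin{theorem}\label{main}
Let $X\to S$ be a proper morphism of analytic spaces with $S$ compact. Then there is a finite list of finite simplicial complexes such that every geometric fibre $X_s$ is homotopy equivalent to one of them. If $X\to S$ is only partially proper and $W\subseteq X$ is semianalytic and relatively compact, then the same holds for the sets $W_s$.
\end{theorem}

\noindent
This follows from a more precise local result. Let $\xi=(\xi_1,\dots,\xi_m)$ be parameter variables and $Y=(Y_1,\dots,Y_n)$. Call $g=\sum_\mu g_\mu(\xi)Y^\mu$, with all $g_\mu\in k\<\xi\>$, \emph{overconvergent} if $\|g_\mu\|r^{|\mu|}\to0$ for some $r>1$. For such $r$ we put $\|g\|_r:=\max_\mu\|g_\mu\|r^{|\mu|}$.

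\begin{theorem}\label{local}
Let $g_1,\dots,g_l$ be overconvergent. Then there is $N$ such that for every complete algebraically closed $K\supseteq k$ and every $x\in(K^\circ)^m$, the closed unit polydisc $\B^n_K$ has a strong deformation retraction onto a subset $\Sigma$ with these properties:
\begin{enumerate}
\item[(i)] each $|g_j(x,Y)|$ is constant on its trajectories;
\item[(ii)] $\Sigma$ is homeomorphic to a semialgebraic set on which the $|g_j(x,Y)|$ become semialgebraic functions of complexity at most $N$.
\end{enumerate}
\end{theorem}

\noindent
The point is that $N$ does not depend on $K$ or $x$. For example, for overconvergent $g$ the Milnor fibres $\{g(x,Y)=c,\ |Y-a|<\varepsilon\}\subseteq\B^n_K$ have finitely many homotopy types as $K,x,c,a,\varepsilon$ all vary. Corollary~\ref{images} bounds the Betti numbers in certain subanalytic families.

We do not treat fields $k$ of positive characteristic, nor affinoid families that are not overconvergent. These two hypotheses enter in an essential way in Lemmas~\ref{prim} and~\ref{reg}, respectively.

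\subsection*{Contents of Sections 2--7}
Section~\ref{top} is on lifting deformations to finite covers. Section~\ref{series} adapts the Weierstrass theory of \cite[Sections 5, 6]{BD}, which goes back to \cite{DD}. Overconvergence, used for a similar purpose by Schoutens \cite{Sch}, replaces the assumption in \cite{BD} that the maximal ideal is principal. Section~\ref{gauss} studies plane curves over algebraically closed valued fields. Section~\ref{step} carries out the inductive step, and Sections~\ref{uniform} and~\ref{global} prove the theorems.

The plan of retracting the fibres of a family of curves and then moving the base is from \cite[Chapters 6, 7, 11]{HL}, as is the use of branching points. There the fibrewise retraction is defined only over an open part of the base, and two further homotopies make up for this. Proposition~\ref{monic} lets us define it over the whole base.

\subsection*{Notation and terminology}
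Valuations are written multiplicatively, and $L^\circ$ is the valuation ring of a valued field $L$. The letters $K$ and $\Omega$ denote complete algebraically closed extensions of $k$ with values in $\R^{\ge}$. Each of them contains a copy of the completed algebraic closure of $k$, so \emph{we assume from now on that $k$ is algebraically closed}. Fix $\pi\in k$ with $0<|\pi|<1$. The Gauss norm is $\|\cdot\|$, and for $n\ge1$ we set $y:=Y_n$ and $Y':=(Y_1,\dots,Y_{n-1})$. ``Monic'' and ``$\disc$'' refer to the last variable listed.

For an affinoid algebra $A$, monic $P\in A[z]$ and $b\in\cM(A)$, let $\nu_P(b)$ be the number of points of $\cM(A[z]/(P))$ above $b$. This is the number of distinct irreducible factors of $P(b,z)$ over the completed residue field $\sH(b)$.

\section{Lifting Deformations}\label{top}

\noindent
This section is purely topological. A \emph{deformation} of a space $B$ is a continuous map $h\colon[0,1]\times B\to B$ such that $h_0$ is the identity and every $h_t$ fixes the \emph{skeleton} $h_1(B)$ pointwise. Its \emph{trajectories} are the paths $t\mapsto h_t(b)$.

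\subsection*{Bounded complexity}
A subset of $\R^q$ has \emph{complexity at most $N$} if $q\le N$ and it is a boolean combination of sign conditions on at most $N$ real polynomials of degree at most $N$. The complexity of a map is that of its graph. First-order definitions of a fixed shape preserve bounded complexity. Cell decompositions and triangulations exist with the number of pieces and the complexity bounded in terms of the complexity of the data; see \cite{BPR}.

\begin{lemma}\label{sa}
\begin{enumerate}
\item[(i)] Let $R\subseteq\Sigma\times\R^q$ be semialgebraic with finite fibres over $\Sigma$. Any continuous map $\Sigma\to\R^q$ whose graph lies in $R$ is semialgebraic, of complexity bounded in terms of that of $R$.
\item[(ii)] Let a finite group $G$ act on a compact set $\Sigma$ by semialgebraic homeomorphisms. Then $\Sigma\to\Sigma/G$ can be realized as a semialgebraic map, of complexity bounded in terms of $G$ and the complexity of the action.
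\end{enumerate}
\end{lemma}
\begin{proof}
For (i), decompose $\Sigma$ into cells over which $R$ is a finite disjoint union of graphs of continuous maps. Cells are connected, so the given map selects one graph over each. For (ii), send $b$ to $(\sigma b)_{\sigma\in G}$ and apply generators of the ring of polynomials invariant under the permutation action of $G$.
\end{proof}

\subsection*{Finite covers}
A \emph{finite cover} is a continuous open surjection $p\colon Z\to B$ of compact Hausdorff spaces with finite fibres. Orbit maps of finite groups are examples. So are the maps $\cM(A[z]/(P))\to\cM(A)$ for monic nonconstant $P$, since finite flat morphisms are open \cite[Section 3.2]{Be2}.

Let $p$ be a finite cover and $\nu(b):=|p^{-1}(b)|$. Let $v_1,\dots,v_d$ be the points above $b$. As $p$ is open and closed, there are disjoint open sets $U_j\ni v_j$ and an open $V\ni b$ with $p^{-1}(V)\subseteq\bigcup_jU_j$ and $V\subseteq\bigcap_jp(U_j)$. We call this a \emph{frame at $b$}. It shows that $\nu$ is lower semicontinuous. Note that a path in $p^{-1}(V)$ stays in one $U_j$, and that a point of $p^{-1}(V)$ in the closure of $U_j$ lies in $U_j$.

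\begin{lemma}\label{path}
Let $\gamma\colon[0,1]\to B$ be a path with $\nu\circ\gamma$ nonincreasing. Each point above $\gamma(t_0)$ is the start of a unique lift of $\gamma|_{[t_0,1]}$. Each point above $\gamma(t)$ lies on a lift of $\gamma$.
\end{lemma}
\begin{proof}
Take a frame at $\gamma(t)$ and an interval $I$, a neighbourhood of $t$, with $\gamma(I)\subseteq V$. For $t'\in I$ with $t'\ge t$, each $U_j$ has exactly one point above $\gamma(t')$, and by compactness this point depends continuously on $t'$. A lift defined on $I\cap[0,t)$ stays in one $U_j$ and tends to $v_j$. These two facts give existence and uniqueness.

Suppose the last claim fails, and let $t$ be the infimum of the times where it does. If $t>0$, take $t'<t$ in $I$. Each $U_j$ has a point above $\gamma(t')$. That point lies on a lift of $\gamma$, which must pass through $v_j$. So the claim holds at $t$, as it does trivially if $t=0$. Then it holds at all later times in $I$, a contradiction.
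\end{proof}

\begin{lemma}\label{lift}
Let $h$ be a deformation of $B$ with skeleton $\Sigma$ such that $\nu$ is nonincreasing on its trajectories. Then $h$ lifts uniquely to a deformation $h'$ of $Z$, with skeleton $p^{-1}(\Sigma)$. If a group acts on $Z$ over $B$, then $h'$ is equivariant and the stabilizer of $h'_t(v)$ is nondecreasing in $t$.
\end{lemma}
\begin{proof}
Define $h'$ by Lemma~\ref{path}. All claims except continuity follow from uniqueness. Suppose $h'$ is discontinuous at some $(t,v)$, and for this $v$ let $t^*$ be the infimum of such $t$. Take a frame at $h_{t^*}(pv)$ with $h'_{t^*}(v)\in U_1$, and neighbourhoods $I$ of $t^*$ (an interval) and $O$ of $v$ with $h(I\times pO)\subseteq V$.

Take $t_1\in I$ with $t_1<t^*$ or $t_1=t^*=0$. Then $h'_{t_1}$ is continuous at $v$, so after shrinking $O$ we have $h'(I\times O)\subseteq U_1$. Let $t\in I$, $t\ge t^*$. Any cluster value of $h'$ at $(t,v)$ lies in $U_1$ and above $h_t(pv)$, and $h'_t(v)$ is the only such point. Thus $h'$ is continuous at all these $(t,v)$, a contradiction.
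\end{proof}

\begin{lemma}\label{cover}
Suppose $B$ is semialgebraic, and $\nu\le N$ is semialgebraic of complexity at most $N$. Then $Z$ is homeomorphic to a semialgebraic set on which $p$ becomes semialgebraic, of complexity bounded in terms of $N$.
\end{lemma}
\begin{proof}
Triangulate $B$ so that $\nu$ is constant on each open simplex $\sigma$. Over $\sigma$ the map $p$ is a covering, hence trivial. A section over $\sigma$ has a limit at each $b\in\bar\sigma$: take a frame at $b$ with $V\cap\sigma$ connected and the $U_j$ small. So it extends continuously to $\bar\sigma$, and the extension restricts to a section over each open face.

Order the pairs (simplex, section) by restriction. The sections map the order complex of this finite poset continuously and bijectively onto $Z$. On this complex $p$ is a simplicial map to the barycentric subdivision of $B$, and the number of simplices is bounded.
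\end{proof}

\section{Power Series over an Ultraproduct}\label{series}

\noindent
\emph{In this section we fix a sequence $(K_i)_{i\in\N}$ of complete algebraically closed extensions of $k$ and a nonprincipal ultrafilter on $\N$.} ``Almost all $i$'' refers to this ultrafilter. The ultraproduct $\KK$ of the $K_i$ is an algebraically closed valued field, with values in the ultrapower of $\R^{\ge}$.

For overconvergent $g$ and $x\in(\KK^\circ)^m$, let $g(x,Y)$ be the element of the ultraproduct of the Tate algebras $K_i\<Y\>$ given by the sequence $g(x_i,Y)$. Following the definition of $K\<Y\>$ in \cite[Section 5]{BD}, we set
$$\T_n\ :=\ \{c\,g(x,Y):\ c\in\KK,\ m\in\N,\ x\in(\KK^\circ)^m,\ g\text{ overconvergent}\}.$$
This is a subring of the ultraproduct: if $|c'|\le|c|\ne0$, then $c'/c$ can serve as a new parameter in $cg+c'g'$. It is a domain, $\T_0=\KK$, and the Gauss norm is multiplicative on it. We write $f_i$ for representatives of $f\in\T_n$.

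\subsection*{Weierstrass division}
The first lemma is the analogue of \cite[Lemma 5.1]{BD}.

\begin{lemma}\label{noeth}
Let $0\ne f\in\T_n$. There are $r>1$, a finite $J\subseteq\N^n$ and overconvergent series $\epsilon_\mu$ with $\|\epsilon_\mu\|_r<1$ such that
$$f\ =\ c\sum_{\mu\in J}u_\mu\big(Y^\mu+\epsilon_\mu(x,Y)\big),$$
where $c\in\KK^\times$, $x\in(\KK^\circ)^m$, $u_\mu\in\KK^\circ$ and $\max_\mu|u_\mu|=1$.
\end{lemma}
\begin{proof}
Let $f$ be a multiple of $g(x,Y)$, with $\|g_\kappa\|r^{|\kappa|}\to0$. The ideal of $k\<\xi\>$ generated by all $g_\kappa$ is closed and is generated by finitely many $g_\mu$, $\mu\in J_0$. By the open mapping theorem $g_\kappa=\sum_{\mu\in J_0}b_{\mu\kappa}g_\mu$ with $\|b_{\mu\kappa}\|\le C\|g_\kappa\|$, for a real constant $C$.

Take a finite $J\supseteq J_0$ with $C\|g_\kappa\|r^{|\kappa|}<1$ for $\kappa\notin J$. Put $\epsilon_\mu:=\sum_{\kappa\notin J}b_{\mu\kappa}Y^\kappa$ for $\mu\in J_0$, and $\epsilon_\mu:=0$ for the other $\mu\in J$. Then $g=\sum_{\mu\in J}g_\mu\cdot(Y^\mu+\epsilon_\mu)$. Now substitute $x$ and factor out the largest $g_\mu(x)$.
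\end{proof}

\noindent
In this lemma $\|f\|=|c|$. Let $n\ge1$. Truncating the $\epsilon_\mu$ shows:
\begin{equation}\label{trunc}
\text{for each real $\varepsilon>0$ there is $f^*\in\T_{n-1}[y]$ with }\|f-f^*\|\le\varepsilon\|f\|.
\end{equation}
For $\tau\in k^n$ with $1<|\tau_j|<r$ for all $j$ we put
$$f^\tau\ :=\ f\big(\tau_1(Y_1+y),\dots,\tau_{n-1}(Y_{n-1}+y),\tau_ny\big)\ \in\ \T_n.$$
The lemma gives $\|f\|\le\|f^\tau\|\le C\|f\|$ for some real $C$.

Call an element of $\T_n$ \emph{regular} if it has the form $M(Y)+\epsilon(x,Y)$, where $M\in\Z[Y]$ is homogeneous and monic in $y$, with $\deg_yM=\deg M$, and $\epsilon$ is overconvergent with $\|\epsilon\|<1$. Products of regular elements are regular.

\begin{lemma}\label{reg}
Given finitely many nonzero $f\in\T_n$, there is $\tau\in k^n$, with all $|\tau_j|>1$ and as close to $1$ as we like, such that each $f^\tau$ is a $\KK^\times$-multiple of a regular element.
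\end{lemma}
\begin{proof}
Write each $f$ as in Lemma~\ref{noeth}, and let $\theta_\mu\in[0,1]$ be the standard part of $|u_\mu|$. Since $|k^\times|$ is dense in $\R^{>}$, we can choose $\tau$ such that for each $f$ the nonzero numbers $\theta_\mu|\tau^\mu|$ are distinct. Let the largest occur for $\mu=\kappa$. Then there is $\varpi\in k$ with $|\varpi|<1$ and
$$|u_\mu\tau^\mu|\ \le\ |\varpi|\,|u_\kappa\tau^\kappa|\qquad(\mu\ne\kappa).$$
In particular $|u_\kappa\tau^\kappa|\ge1$. Hence $f(\tau_1Y_1,\dots,\tau_nY_n)/(cu_\kappa\tau^\kappa)$ equals
$$Y^\kappa+\varpi\sum_{\mu\ne\kappa}v_\mu Y^\mu+\sum_\mu v'_\mu\,\epsilon_\mu(x,\tau_1Y_1,\dots,\tau_nY_n)$$
with all $v_\mu,v'_\mu\in\KK^\circ$, which we take as new parameters. Replacing $Y_j$ by $Y_j+y$ for $j<n$ turns $Y^\kappa$ into a polynomial $M$ as required.
\end{proof}

\begin{lemma}\label{div}
Let $f\in\T_n$ be regular. There is a monic $D\in\T_{n-1}[y]$ with $\|D\|=1$ and $|f_i|=|D_i|$ on $\B^n_{K_i}$ for almost all $i$, such that $f/D$ is a unit of $\T_n$. Each $a\in\T_n$ equals $qD+b$ with $q\in\T_n$, $b\in\T_{n-1}[y]$ and $\|q\|,\|b\|\le\|a\|$.
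\end{lemma}
\begin{proof}
Let $f=M+\epsilon(x,Y)$ and $a=cg(x,Y)$. Take $r\in|k^\times|$, $r>1$, so close to $1$ that $g$ and $\epsilon$ converge for radius $r$ and $\|\epsilon\|_r<1$. On the polydisc $|\xi|\le1$, $|Y|\le r$, the series $M+\epsilon$ is $y$-distinguished of degree $\deg M$, as $M$ is homogeneous. Apply Weierstrass preparation and division there \cite[5.2.1, 5.2.2]{BGR}, and substitute $x$.

For almost all $i$ the series $f_i$ is $y$-distinguished of the same degree on $\B^n_{K_i}$. By uniqueness our identities are the Weierstrass preparation and division in $K_i\<Y\>$. This gives the norm estimates, and a unit of $K_i\<Y\>$ has constant absolute value on $\B^n_{K_i}$.
\end{proof}

\noindent
We call $D$ the \emph{Weierstrass polynomial} of $f$. It is multiplicative in $f$.

\subsection*{Making finite covers polynomial in one variable}
The discriminant of a given cover may have infinitesimal norm, and then \eqref{trunc} is too weak to approximate its equation. In characteristic $0$ a better equation exists.

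\begin{lemma}\label{prim}
Let $P\in\T_n[z]$ be monic and nonconstant. There are a monic $P'\in\T_n[z]$, a nonzero $d\in\T_n$ and a real $C$ such that:
\begin{enumerate}
\item[(i)] the coefficients of $P'$ have norm at most $C$, and $\|\disc P'\|\ge C^{-1}$;
\item[(ii)] over $A:=\T_n[1/d]$, the algebra $A[z]/(P')$ is isomorphic to the quotient of $A[z]/(P)$ by a finitely generated nilpotent ideal.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $E$ be the fraction field of $\T_n$ and $\cO\subseteq E$ the valuation ring of elements whose norm is bounded by a real number. Its residue field $\kappa$ contains $k$, so has characteristic $0$. Its value group is a quotient of $|\KK^\times|$, so is divisible.

Let $E'$ be $E[z]/(P)$ modulo its nilradical, a product of fields. Let $\kappa_1,\dots,\kappa_q$ be the residue fields of the integral closure $\cO'$ of $\cO$ in $E'$. There is neither ramification nor defect, so $\sum_j[\kappa_j:\kappa]=[E':E]$. Choose generators of the $\kappa_j$ over $\kappa$ with distinct minimal polynomials, and lift them simultaneously to $\zeta\in\cO'$.

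The characteristic polynomial $P'\in\cO[z]$ of $\zeta$ reduces to the product of these minimal polynomials. So $\disc P'\in\cO^\times$ and $E'=E[\zeta]$. Multiplying $\zeta$ by a common denominator of norm $1$ of the coefficients, we arrange $P'\in\T_n[z]$. This gives (i), and (ii) follows by clearing denominators.
\end{proof}

\noindent
We also need the following form of Krasner's lemma.

\begin{lemma}\label{krasner}
Let $E$ be a henselian valued field and $P,Q\in E^\circ[z]$ monic of the same degree. Suppose all coefficients of $P-Q$ have absolute value less than $|\disc P|^2$. Then $|\disc Q|=|\disc P|$, and $P$ and $Q$ have the same number of irreducible factors.
\end{lemma}
\begin{proof}
Let $\zeta$ be a root of $P$ and $\delta:=|(\partial P/\partial z)(\zeta)|$. Then $|\disc P|\le\delta\le|\zeta-\zeta'|$ for every other root $\zeta'$. By Hensel's lemma $Q$ has a unique root at distance less than $\delta$ from $\zeta$. This gives a Galois equivariant bijection between the roots that preserves their mutual distances.
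\end{proof}

\begin{proposition}\label{poly}
Let $n\ge1$, let $f_1,\dots,f_l\in\T_n$ be nonzero, and let $P_1,\dots,P_m\in\T_n[z]$ be monic and nonconstant. There are $\tau$ with all $|\tau_j|>1$, $\lambda\in k^\times$, and monic polynomials
$$D_1,\dots,D_{l'}\in\T_{n-1}[y]\quad(l'\ge l),\qquad P_j^*,\ \bar P_j\in\T_{n-1}[y][z]\quad(j\le m),$$
all with coefficients of norm at most $1$, with the following properties. Put $D:=yD_1\cdots D_{l'}$. Then for almost all $i$ we have on $\B^n_{K_i}$, omitting the index $i$:
\begin{enumerate}
\item[(i)] $|f_j^\tau|$ is a constant multiple of $|D_j|$, for $j\le l$;
\item[(ii)] $|\disc P_j^*|\ge|\lambda D|$;
\item[(iii)] $\nu_{P_j^\tau}=\nu_{P_j^*}$ where $D\ne0$, and $\nu_{P_j^\tau}=\nu_{\bar P_j}$ where $D=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $P_j'$ and $d_j$ for $P_j$ as in Lemma~\ref{prim}. Apply Lemma~\ref{reg} to the $f_j$, $d_j$ and $\disc P_j'$. We take $\tau$ so close to $1$ that it can also be substituted in the finitely many identities expressing Lemma~\ref{prim}(ii). Replace all data by their transforms under $\tau$. This preserves Lemma~\ref{prim}(i), with another $C$.

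Let $D_1,\dots,D_{l'}$ be the Weierstrass polynomials of the resulting regular elements, those of the $f_j$ coming first. This gives (i). Scaling the roots of $P_j$ by an element of $\KK^\times$, and those of $P_j'$ by an element of $k^\times$, we arrange that all their coefficients have norm at most $1$. The functions $\nu$ do not change.

Take $\lambda\in k^\times$ with $|\lambda|\le\|\disc P_j'\|$ for all $j$. As all factors of $D$ have norm $1$, we get $|\disc P_j'|\ge|\lambda D|$ on the polydisc. Where $D\ne0$ we have $d_j\ne0$, and so $\nu_{P_j}=\nu_{P_j'}$.

By Lemma~\ref{div}, each nonleading coefficient of $P_j'$ has the form $qD^2+b$ with $\|q\|,\|b\|\le1$ and $b\in\T_{n-1}[y]$. Use \eqref{trunc} to replace $q$ by $q^*\in\T_{n-1}[y]$ with $\|q-q^*\|<|\lambda|^2$, and call the result $P_j^*$. At a point where $D\ne0$, the coefficients of $P_j'-P_j^*$ have absolute value less than $|\lambda D|^2\le|\disc P_j'|^2$. Lemma~\ref{krasner} now gives (ii) and the first half of (iii). For the second half, obtain $\bar P_j$ from $P_j$ by replacing each nonleading coefficient by its remainder modulo $D$.
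\end{proof}

\section{Gauss Valuations and Branching Balls}\label{gauss}

\noindent
\emph{In this section $L$ is an algebraically closed valued field extension of $k$, of any rank, and $P\in L[y][z]$ is monic and nonconstant in $z$.} Algebraically closed nontrivially valued fields eliminate quantifiers in the language with sorts for the field and for its values; see \cite[Theorem 2.1.1]{HHM}. In particular all extensions between our fields $L$ are elementary.

For $a\in L$ and $r\in|L|$, let $B(a,r)\subseteq L$ be the closed ball and $\eta_{a,r}$ its Gauss valuation on $L[y]$:
$$\eta_{a,r}(q)\ :=\ \max_j|\partial_jq(a)|\,r^j,\qquad\partial_j:=\tfrac1{j!}(\partial/\partial y)^j.$$
Let $\Val_P(a,r)$ be the finite set of valuations $L[y,z]\to|L|$ that extend $\eta_{a,r}$ and vanish at $P$, and let $\nu_P(a,r)$ be its size. For $r=0$ these valuations correspond to the roots of $P(a,z)$. For $r>0$ they correspond to the distinct irreducible factors of $P$ over the henselization of $(L(y),\eta_{a,r})$.

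If $\Lambda$ is a $k$-algebra and $s\colon\Lambda\to L$ a morphism, a subscript $s$ means that $s$ is applied to the coefficients.

\subsection*{Separating the extensions}

\begin{lemma}\label{qe}
Let $Q\in\Lambda[y][z]$ be monic and $g$ a finite tuple in $\Lambda[y,z]$. There are a finite tuple $q$ in $\Lambda[y]$ and a boolean combination $\theta$ of inequalities between monomials such that for all $L,s,a,r$ and all tuples $\gamma$ in $|L|$,
$$w(g_s)=\gamma\text{ for some }w\in\Val_{Q_s}(a,r)\quad\Longleftrightarrow\quad\theta\big(\eta_{a,r}(q_s),\gamma\big).$$
\end{lemma}
\begin{proof}
Eliminate the quantifier in $\exists z\,(Q(y,z)=0\wedge|g(y,z)|=\gamma)$, treating the coefficients as variables. Evaluate at an element $y$ that induces $\eta_{a,r}$, in an algebraically closed valued extension of $L$. The valuations in question are those given by the roots $z$ of $Q_s(y,z)$ in that extension.
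\end{proof}

\noindent
The Riemann-Roch argument in the next lemma is from \cite[Chapter 7]{HL}.

\begin{lemma}\label{rr}
If $P$ has total degree at most $e$, then any two elements of $\Val_P(a,r)$ differ on a polynomial of total degree at most $N:=3e^2+3$.
\end{lemma}
\begin{proof}
For $r=0$ use a polynomial $z-c$. Let $r>0$. Each valuation vanishes on exactly one irreducible factor of $P$, and we can assume it is the same factor $P_0$ for both, of degree $e_0$. So they are valuations on the function field $E$ of the curve $P_0=0$, whose genus is $g\le e^2$.

The group $E^\times$ is generated by the functions with at most $g+1$ poles. Indeed, let $f$ have more poles than that, including $q_1,\dots,q_{g+1}$ (with multiplicity), and let $p$ be a zero of $f$. By Riemann-Roch there is $f_1\ne0$ in $\mathcal L(q_1+\cdots+q_{g+1}-p)$, and $f/f_1$ has fewer zeros than $f$.

So the two valuations differ on some $f$ with at most $g+1$ poles. Let $V\subseteq E$ be the image of the polynomials of degree at most $N$. Then $\dim V\ge e_0N-e^2$. Both $V$ and $fV$ lie in the Riemann-Roch space of an effective divisor of degree at most $e_0N+g+1$, which has dimension at most $e_0N+g+2$. By the choice of $N$ this forces $V\cap fV\ne0$. Thus $f$ is a quotient of two elements of $V$.
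\end{proof}

\noindent
By Lemmas~\ref{qe} and~\ref{rr}, \emph{for $P$ of bounded degree, $\nu_P(a,r)$ is a definable function of $a$, $r$ and the coefficients of $P$}, uniformly in $L$.

For the next lemma we use Kuhlmann's stability theorem \cite[Theorem 1.1]{Ku} in this form: if $L_0$ is algebraically closed and a valuation on $L_0(y)$ is residue transcendental or value transcendental over $L_0$, then the henselization of $L_0(y)$ is defectless.

\begin{lemma}\label{descent}
Let $L_0\subseteq L$ be algebraically closed, $P\in L_0[y,z]$, $a\in L_0$ and $r\in|L|$. Then distinct elements of $\Val_P(a,r)$ differ on $L_0[y,z]$.
\end{lemma}
\begin{proof}
The case $r=0$ is clear, so let $r>0$, and arrange $a=0$. Let $E_0\subseteq E$ be the henselizations of $L_0(y)\subseteq L(y)$. It suffices to show that an element $\zeta$ of degree $d$ over $E_0$ has degree at least $d$ over $E$.

Suppose $r\in|L_0|$, and arrange $r=1$. By stability, $\res E_0(\zeta)$ has degree $d$ over $(\res L_0)(\res y)$. As $\res y$ is transcendental over $\res L$, the fields $\res E_0(\zeta)$ and $\res L$ are algebraically disjoint over the algebraically closed field $\res L_0$. So they are linearly disjoint, and $[\res E(\zeta):\res E]\ge d$.

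Suppose $r\notin|L_0|$. Then $\res E_0=\res L_0$ and $|E_0^\times|=|L_0^\times|\times r^{\Z}$, so by stability $E_0(\zeta)$ has ramification index $d$. Thus there is $v\in E_0(\zeta)$ with $|v|^d=r$, and $\res(v^d/y)\in\res L_0$. Take $c\in L$ with $|c|=|v|$. Then $\res(v/c)$ is a $d$th root of a constant multiple of $\res(y/c^d)$, which generates the rational function field $\res E$ over $\res L$. Again $[\res E(\zeta):\res E]\ge d$.
\end{proof}

\noindent
\emph{From now on $\Lambda:=k[U_1,\dots,U_M]$, and $\bar\Lambda$ is its integral closure in an algebraic closure of its fraction field.} The next result is a family version of \cite[Th\'eor\`eme 2.8]{Du1} in one variable.

\begin{proposition}\label{sep}
Let $Q\in\Lambda[y][z]$ be monic and $\alpha\in\bar\Lambda$. There is a finite $\G\subseteq\bar\Lambda[y,z]$ such that for all $L$, all $s\colon\bar\Lambda\to L$ and all $r\in|L|$, distinct elements of $\Val_{Q_s}(s(\alpha),r)$ differ on some $g_s$ with $g\in\G$.
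\end{proposition}
\begin{proof}
Fix $L,s,r$. The fraction field $L_0$ of $s(\bar\Lambda)$ is algebraically closed. By Lemma~\ref{descent}, after clearing denominators, some finite $\G$ works for these data. That $\G$ works means that the valuations give $\nu_{Q_s}(s(\alpha),r)$ different tuples of values on it. This is a first-order condition on $r$ and finitely many values of $s$, and it persists when $\G$ grows. Now use compactness.
\end{proof}

\subsection*{Branching balls}
For $r\in|L^\times|$, call $B(a,r)$ a \emph{branching ball} of $P$ if there are $r'>r$ in $|L|$ arbitrarily close to $r$ with $\nu_P(a,r')>\nu_P(a,r)$. This is a first-order condition. For $L=K$ we extend $\nu_P(a,r)$ to all real $r\ge0$, as the number of points of the Berkovich curve $P=0$ above $\eta_{a,r}$.

\begin{lemma}\label{curve}
Let $L=K$ and let $P$ have total degree at most $e$. For each $a$ the function $\nu_P(a,\cdot)$ is locally constant on $\R^{>}$ outside a finite subset of $|K^\times|$. Moreover, $P$ has at most $e+e^2$ branching balls.
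\end{lemma}
\begin{proof}
Let $C$ be the disjoint union of the smooth projective models of the components of $P=0$, with its finite map $y\colon C\to\mathbb P^1$. Given $a_1,\dots,a_m\in K$, let $T\subseteq\mathbb P^{1,\mathrm{an}}$ be the union of the paths from the $a_j$ to $\infty$.

By \cite[Theorem A]{ABBR}, a finite morphism of smooth projective curves over $K$ restricts to a finite harmonic morphism between suitable skeleta, with prescribed punctures on the target. So $T$ has a finite subdivision with the following properties. Its vertices are $\infty$, the $a_j$, and points $\eta_{a_j,r}$ with $r\in|K^\times|$. The preimage of $T$ is a graph whose open edges map homeomorphically onto open edges. The first Betti number of this graph is at most the sum of the genera, so at most $e^2$. This gives the first claim.

Now let the $B(a_j,r_j)$ be $m$ distinct branching balls. Make the $\eta_{a_j,r_j}$ vertices, and let $T_0\subseteq T$ be the union of the paths from them to $\infty$. Each vertex $v\ne\infty$ of $T_0$ has one edge $\ell_v$ leading towards $\infty$. Writing $\nu$ for the number of preimages, $\nu(\ell_v)\ge\nu(v)$ by semicontinuity, strictly so for $v=\eta_{a_j,r_j}$. The preimage of $T_0$ therefore has Euler characteristic
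$$\nu(\infty)+\sum_{v\ne\infty}\big(\nu(v)-\nu(\ell_v)\big)\ \le\ e-m.$$
Hence $m-e\le e^2$.
\end{proof}

\begin{corollary}\label{rational}
Let $k\subseteq L_0\subseteq L$ with $L_0$ algebraically closed, and $P\in L_0[y,z]$. Then every branching ball of $P$ in $L$ meets $L_0$.
\end{corollary}
\begin{proof}
The bound in Lemma~\ref{curve} is first-order, so it passes from $k$ to $L_0$. Thus $P$ has finitely many branching balls in $L_0$, and the elementary extension $L$ has no others.
\end{proof}

\noindent
In a family, the centres of the branching balls are algebraic functions of the parameters, and may have poles and points of indeterminacy. We now show that one \emph{monic} polynomial nevertheless has a zero in each of them.

\begin{proposition}\label{monic}
Let $Q\in k^\circ[U][y][z]$ and $D\in k^\circ[U][y]$ be monic and nonconstant, and $\lambda\in k^\times$. There is a monic $F\in\Lambda[y]$ with the following property. If $s\in(L^\circ)^M$, $a\in L^\circ$, $r<1$,
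$$|\disc Q_s(a)|\ \ge\ |\lambda D_s(a)|,$$
and $B(a,r)$ is a branching ball of $Q_s$, then $F_s$ has a zero in $B(a,r)$.
\end{proposition}
\begin{proof}
Suppose not. Products of monic polynomials are monic, so compactness gives $L,s,a,r$ satisfying the hypotheses such that $\beta:=B(a,r)$ contains no zero of $F_s$ for \emph{any} monic $F\in\Lambda[y]$. In particular $|D_s|$ has a constant value $\delta>0$ on $\beta$, and $\delta\le1$. For all $r'$ we have
\begin{equation}\label{lower}
\eta_{a,r'}(\disc Q_s)\ \ge\ |\disc Q_s(a)|\ \ge\ |\lambda|\delta.
\end{equation}
The coefficients of $Q_s(y,z)-Q_s(a,z)$ have $\eta_{a,r}$-value at most $r$. If $r<|\lambda|^2\delta^2$, then Lemma~\ref{krasner} gives $\nu_{Q_s}(a,r)=\deg_zQ$, the largest possible value, and $\beta$ is not branching. So $r\ge|\lambda|^2\delta^2$.

Put $\varepsilon:=|\pi|\delta<1$ and
$$\cO:=\{c\in L:\ |c|\le\varepsilon^{-j}\text{ for some }j\in\N\},\qquad\fm:=\{c\in L:\ |c|\le\varepsilon^j\text{ for all }j\in\N\}.$$
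Then $\cO$ is a valuation ring containing $k$ and $L^\circ$, with maximal ideal $\fm$. Let $C\supseteq k$ be a maximal subfield of $\cO$. It is algebraically closed, since $\cO$ is integrally closed in $L$. Also $\cO=C+\fm$: an element $c\in\cO$ outside $C+\fm$ has residue transcendental over $C$, and then $C(c)\subseteq\cO$.

Take $s'\in C^M$ with $s\equiv s'$ modulo $\fm$. Then $Q_s\equiv Q_{s'}$ modulo $\fm$. By \eqref{lower} and Lemma~\ref{krasner}, $\nu_{Q_s}(a,r')=\nu_{Q_{s'}}(a,r')$ for $r\le r'\le1$. So $\beta$ is a branching ball of $Q_{s'}$. By Corollary~\ref{rational} it contains an element algebraic over $k(s')$. Thus there is $H\in\Lambda[y]$ such that $H_{s'}$ is nonzero and has a zero in $\beta$.

The leading coefficient of $H_{s'}$ lies in $C^\times$, so not in $\fm$, and $r\ge|\lambda|^2\delta^2$. Hence $\eta_{a,r}(H_{s'})>\varepsilon^j$ for some $j>\deg_yH$. The polynomial
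$$F\ :=\ D^j+\pi^{-j}H\ \in\ \Lambda[y]$$
is monic, and $\pi^jF_s-H_{s'}=\pi^jD_s^j+(H_s-H_{s'})$ has $\eta_{a,r}$-value at most $\varepsilon^j$. So $F_s$ and $H_{s'}$ have equally many zeros in $\beta$, by their Newton polygons. This contradicts the choice of $\beta$.
\end{proof}

\section{Retracting a Family of Discs}\label{step}

\noindent
Consider finitely many analytic functions $f$ and finitely many functions $\nu$ with values in $\N$ on a polydisc. A deformation is \emph{$N$-adapted} to them if:
\begin{itemize}
\item each $|f|$ is constant and each $\nu$ is nonincreasing on its trajectories;
\item its skeleton is homeomorphic to a semialgebraic set on which the tuple of all $|f|$ and $\nu$ is a semialgebraic map of complexity at most $N$.
\end{itemize}

\noindent
\emph{In this section we fix $n\ge1$, $\lambda\in k^\times$, and monic polynomials $D_1,\dots,D_l\in k^\circ[U][y]$ and $P_j^*,\bar P_j\in k^\circ[U][y][z]$ for $j=1,\dots,m$, the latter nonconstant in $z$.} Put $D:=yD_1\cdots D_l$.

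A \emph{specialization} over $K$ is a tuple $u\in K\<Y'\>^M$ of elements of norm at most $1$ such that, after substituting $u$ for $U$, we have $|\disc P_j^*|\ge|\lambda D|$ on $\B^n_K$ for all $j$. Given $u$, let $\nu_j$ be the function on $\B^n_K$ that equals $\nu_{P_j^*}$ where $D\ne0$ and $\nu_{\bar P_j}$ where $D=0$.

\begin{proposition}\label{induct}
There is a finite set of monic polynomials $\Pi\in\Lambda[z]$, and for each $N$ a number $N'$, such that the following holds for every $K$ and every specialization over $K$. If $\B^{n-1}_K$ has a deformation $N$-adapted to the coefficients of the $\Pi$ and to the $\nu_\Pi$, then $\B^n_K$ has a deformation $N'$-adapted to $D_1,\dots,D_l$ and $\nu_1,\dots,\nu_m$.
\end{proposition}

\noindent
The proof takes up the rest of this section. We first retract each disc onto a finite tree, and then move the trees along the deformation of the base.

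\subsection*{Choices that do not depend on the specialization}
Take $F_j$ for $P_j^*,D,\lambda$ as in Proposition~\ref{monic}. Let $\mathcal A\subseteq\bar\Lambda$ be the set of roots of $F:=DF_1\cdots F_m$, so $0\in\mathcal A$. Put $Q:=z\prod_jP_j^*\bar P_j$.

Take a finite $\G\subseteq\bar\Lambda[y,z]$ that satisfies Proposition~\ref{sep} for $Q$ and every $\alpha\in\mathcal A$. We arrange that it contains all $P_j^*$ and $\bar P_j$ and the set $\G_0:=\{y-\alpha:\alpha\in\mathcal A\}$. Let $\Lambda'$ be the integral closure of $\Lambda$ in a finite Galois extension of its fraction field, with group $G$, such that $\G\subseteq\Lambda'[y,z]$. Enlarge $\G$ to be $G$-stable. Lemma~\ref{qe}, applied over $\Lambda'$ to $Q$ and $\G$, gives a tuple $q$ and a formula $\theta$.

Let $\cC\subseteq\Lambda'$ be a finite set containing $\mathcal A$ and all $\partial_jq'(\alpha)$, with $q'$ in $q$ and $\alpha\in\mathcal A$. We also include the elements $\sum_jc^jb_j$ for $c=1,\dots,p|G|^2+1$, where $b_1,\dots,b_p$ generate the $k$-algebra $\Lambda'$. For any morphism $s$ from $\Lambda'$ to a field, one of these elements takes different values under any two different morphisms $s\circ\sigma$, $\sigma\in G$. The polynomials in the proposition are
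$$\Pi_w\ :=\ \prod_{\sigma\in G}(z-\sigma w)\ \in\ \Lambda[z]\qquad(w\in\cC).$$

Now fix $K$ and a specialization. Put $B_0:=\B^{n-1}_K$ and $B:=\B^n_K$, and let $Z\to B$ be the cover $Q=0$. Let $B_0',B',Z'$ be obtained from these by tensoring their affinoid algebras with $\Lambda'$ over $\Lambda$.

The group $G$ acts transitively on the extensions to $\Lambda'$ of any morphism from $\Lambda$ to an algebraically closed field. Hence $B_0=B_0'/G$, $B=B'/G$ and $Z=Z'/G$. The points of $B_0'$ above $b\in B_0$ are the Galois orbits of the extensions of $\Lambda\to\sH(b)$. By the choice of $\cC$ their number is
\begin{equation}\label{count}
\max_{w\in\cC}\ \nu_{\Pi_w}(b).
\end{equation}

\subsection*{Retracting onto trees}
For $b$ in $B$ or $B'$ and $t\in[0,1]$, define the point $b_t$ as in \cite[Section 6.1]{Be1} by
$$|f|(b_t)\ :=\ \max_j\ |\partial_jf|(b)\,t^j.$$
It depends continuously on $(t,b)$, has the same image in the base as $b$, and satisfies $(b_t)_{t'}=b_{\max(t,t')}$. If $b$ comes from a geometric point of the base together with a value $a$ of $y$, then $b_t$ is the image of $\eta_{a,t}$.

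The function $\rho:=\min_{\alpha\in\mathcal A}|y-\alpha|\le|y|\le1$ on $B'$ is continuous and $G$-invariant, so it descends to $B$. We have $|y-\alpha|(b_t)=|y-\alpha|(b)$ for $t\le\rho(b)$. Therefore
$$\Phi_t(b)\ :=\ b_{t\rho(b)}$$
defines deformations of $B'$ and of $B$ that preserve $\rho$, $|D|$ and all $|D_j|$. Let $\Gamma'$ and $\Gamma=\Gamma'/G$ be their skeleta. The points of $\Gamma'$ above $s\in B_0'$ are the images of the $\eta_{\alpha(s),r}$ with $\alpha\in\mathcal A$, $|\alpha(s)|\le1$ and $r\in[0,1]$.

\begin{lemma}\label{first}
Each $\nu_j$ is nonincreasing on the trajectories of $\Phi$ in $B$.
\end{lemma}
\begin{proof}
Points with $D=0$ have $\rho=0$ and do not move. Let $D(b)\ne0$ and $P:=P_j^*$. It suffices to show $\nu_P(b_t)\le\nu_P(b)$ for $t\le\rho(b)$, since this applies equally to the other points of the trajectory.

Let $\Omega$ be the completed algebraic closure of $\sH(b)$, and put $s:=u(b)$ and $a:=y(b)$. For $r<\rho(b)$ the ball $B(a,r)\subseteq\Omega$ contains no zero of $F_s$. By Proposition~\ref{monic} it is not a branching ball of $P_s$. Moreover $\nu_{P_s}(a,0)=\deg_zP$ is the largest possible value, as $\disc P_s(a)\ne0$. By Lemma~\ref{curve} and lower semicontinuity, $\nu_{P_s}(a,\cdot)$ is nonincreasing on $[0,\rho(b)]$.

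Apply Lemma~\ref{path} to the path $r\mapsto\eta_{a,r}$ and the cover $P_s=0$ of the disc over $\Omega$. We get a surjection from the roots of $P_s(a,z)$ onto the points above $\eta_{a,t}$. By uniqueness of lifts it is equivariant for the absolute Galois group of $\sH(b)$, which fixes the path. The points above $\eta_{a,t}$ in turn map onto the points above $b_t$, and conjugate points have the same image. So $\nu_P(b_t)$ is at most the number of Galois orbits of roots, which is $\nu_P(b)$.
\end{proof}

\subsection*{Moving the trees}
Let $\Upsilon'\subseteq Z'$ be the preimage of $\Gamma'$. For $s\in B_0'$ put $c(s):=(|w(s)|)_{w\in\cC}$.

\begin{lemma}\label{embed}
There is a semialgebraic set $\Theta\subseteq\R^{\cC}\times\R^{\G}$, independent of $K$ and $u$, such that the projection to $B_0'$ and the functions $|g|$, $g\in\G$, identify
$$\Upsilon'\ =\ \{(s,\gamma)\in B_0'\times\R^{\G}:\ (c(s),\gamma)\in\Theta\}$$
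as topological spaces. They identify $\Gamma'$ with the projection of this set to $B_0'\times\R^{\G_0}$. The group $G$ acts through its action on $B_0'$ and by permuting coordinates.
\end{lemma}
\begin{proof}
Fix $s\in B_0'$ and an extension $\Omega$ of $\sH(s)$ with $|\Omega|=\R^{\ge}$. A point of $\Gamma'$ above $s$ is determined by the values $|y-\alpha|$. Indeed, it is the image of $\eta_{\alpha(s),r}$, where $r$ is the least of these values and $\alpha$ attains it. The points of $\Upsilon'$ above it all come from $\Val_{Q_s}(\alpha(s),r)$, so $\G$ separates them by Proposition~\ref{sep}.

Both maps are thus continuous injections of compact spaces. By Lemma~\ref{qe}, $(s,\gamma)$ is in the image of $\Upsilon'$ iff for some $\alpha\in\mathcal A$ and $r\in[0,1]$,
$$|\alpha(s)|\le1\quad\text{and}\quad\theta\big(\max_j|\partial_jq(\alpha)(s)|\,r^j,\ \gamma\big),$$
with the maximum taken in each coordinate. This is a fixed semialgebraic condition on $c(s)$ and $\gamma$. The last claim holds because $\G$ and $\G_0$ are $G$-stable.
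\end{proof}

\begin{proof}[Proof of Proposition~\ref{induct}]
Let $h$ be a deformation of $B_0$ as in the hypothesis, with skeleton $\Sigma_0$. By \eqref{count} and Lemma~\ref{lift} it lifts to an equivariant deformation $h'$ of $B_0'$, whose skeleton $\Sigma_0'$ is the preimage of $\Sigma_0$.

The absolute values of the roots of $\Pi_w$ form a finite set determined by the absolute values of its coefficients, through the Newton polygon. So $|w|$ takes finitely many values on each trajectory of $h'$, and is therefore constant on it. Thus $h'$ preserves $c$. In the coordinates of Lemma~\ref{embed} we can now put
$$\Psi_t(s,\delta)\ :=\ (h'_t(s),\delta)\qquad\big((s,\delta)\in\Gamma'\subseteq B_0'\times\R^{\G_0}\big).$$
This is an equivariant deformation of $\Gamma'$, so it descends to $\Gamma$. It preserves all $|y-\alpha|$, hence $|D|$ and the $|D_j|$.

Let $P$ be one of the $P_j^*,\bar P_j$, and let $b\in\Gamma$ be the image of $(s,\delta)\in\Gamma'$. The cover $P=0$ is the part of $Z$ where $|P|=0$. So $\nu_P(b)$ is the number of orbits of the group $\operatorname{Stab}(s)\cap\operatorname{Stab}(\delta)$ on the finite set
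\begin{equation}\label{fibre}
\{\gamma\in\R^{\G}:\ (c(s),\gamma)\in\Theta,\ \gamma|_{\G_0}=\delta,\ \gamma_P=0\}.
\end{equation}
Along a trajectory of $\Psi$ this set is constant, and the group is nondecreasing by Lemma~\ref{lift}. Hence $\nu_P$ is nonincreasing, and so is each $\nu_j$. Together with Lemma~\ref{first}, this shows that $\Phi$ followed by $\Psi$ is a deformation of $B$ with the required behaviour on trajectories. Its skeleton is $\Sigma'/G$, where $\Sigma'$ is the part of $\Gamma'$ above $\Sigma_0'$.

It remains to bound the complexity. Below, ``bounded'' means in terms of $N$ and the choices made before $K$ and $u$. By \eqref{count} and Lemma~\ref{cover}, we can regard $\Sigma_0'\to\Sigma_0$ as a semialgebraic map of bounded complexity. By Lemma~\ref{sa}(i), the action of $G$ on $\Sigma_0'$ is then semialgebraic of bounded complexity. So is $c$, by the same lemma and the Newton polygons of the $\Pi_w$.

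By Lemma~\ref{embed} the same is true of $\Sigma'$, the action of $G$ on it, and the functions $|D|$ and $|D_j|$. By \eqref{fibre} it is true of the pullbacks of the $\nu_j$. Now apply Lemma~\ref{sa}(ii).
\end{proof}

\section{Uniform Skeleta}\label{uniform}

\noindent
We return to the setting of Section~\ref{series}.

\begin{theorem}\label{ultra}
Let $f_1,\dots,f_l\in\T_n$, and let $P_1,\dots,P_m\in\T_n[z]$ be monic. There is $N$ such that for almost all $i$, the polydisc $\B^n_{K_i}$ has a deformation $N$-adapted to the $f_{j,i}$ and the $\nu_{P_{j,i}}$.
\end{theorem}
\begin{proof}
By induction on $n$. For $n=0$ the polydisc is a point. Let $n\ge1$. We can assume that all $f_j$ are nonzero, that all $P_j$ are nonconstant, and that $Y_1,\dots,Y_n$ are among the $f_j$. Apply Proposition~\ref{poly}.

It suffices to treat the transformed data $f_j^\tau,P_j^\tau$. Indeed, the substitution identifies the original polydisc with the subset where $|Y_j^\tau|\le1$ for all $j$. An adapted deformation preserves this subset, and its restriction is adapted to the original data with bounded complexity.

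Replace each nonleading coefficient in $\T_{n-1}$ of the polynomials $D_j,P_j^*,\bar P_j$ by a new indeterminate. This gives data as in Section~\ref{step}, and a tuple $u\in\T_{n-1}^M$ such that $u_i$ is a specialization for almost all $i$, by Proposition~\ref{poly}(ii).

Take the polynomials $\Pi$ of Proposition~\ref{induct} for these data. They do not depend on $i$, and $\Pi(u,z)\in\T_{n-1}[z]$. So the inductive hypothesis provides, for some $N$ and almost all $i$, the deformation of $\B^{n-1}_{K_i}$ that Proposition~\ref{induct} requires. The resulting deformation of $\B^n_{K_i}$ is adapted to the $f_j^\tau$ and the $\nu_{P_j^\tau}$, with bounded complexity, by (i) and (iii) of Proposition~\ref{poly}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Suppose that for each $i$ the bound $N=i$ fails for some $K_i$ and $x_i$. This contradicts Theorem~\ref{ultra} for the elements $g_j(x,Y)\in\T_n$, where $x$ is the class of $(x_i)$.
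\end{proof}

\section{Finitely Many Homotopy Types}\label{global}

\noindent
Let $S$ be compact. We call $\varphi\colon X\to S$ \emph{partially proper} if it is separated and $S$ is a finite union of affinoid domains $S_0$ with the following property. Each point $v\in\varphi^{-1}(S_0)$ lies in an affinoid domain $V\subseteq\varphi^{-1}(S_0)$ that has a closed immersion $\iota\colon V\to S_0\times\B^d$ over $S_0$ with $|\iota(v)|<1$. Here $|\iota|$ is the maximum of the absolute values of the $d$ coordinates.

Proper morphisms have this property by Kiehl's definition \cite[9.6.2]{BGR}, which agrees with that of Berkovich by \cite{Te}. For $r\le1$ the set $\{|\iota|<r\}$ lies in the relative interior of $V$ over $S_0$, so it is open in $\varphi^{-1}(S_0)$; see \cite[Section 1.5]{Be2}.

\subsection*{Gluing the charts}
We use two standard facts on homotopy colimits over the nonempty subsets $J$ of a finite set; see \cite[Proposition 4.1]{Se} and \cite[Section 4.G]{Hat}. First, a space with a finite numerable open cover is homotopy equivalent to the homotopy colimit of the intersections. Second, a map of diagrams that is a homotopy equivalence at each $J$ induces a homotopy equivalence of homotopy colimits.

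The next result contains Theorem~\ref{main}.

\begin{theorem}\label{final}
Let $S$ be compact, $X\to S$ partially proper, $W\subseteq X$ semianalytic and relatively compact, and $f_1,\dots,f_l\in\cO(X)$. There is a finite list of finite simplicial complexes such that for every geometric point $s$ of $S$ and all intervals $I_1,\dots,I_l\subseteq\R$, the space
$$W_{s,I}\ :=\ \{v\in W_s:\ |f_1(v)|\in I_1,\dots,|f_l(v)|\in I_l\}$$
is homotopy equivalent to one of them.
\end{theorem}
\begin{proof}
We can assume that $S=S_0$ is a closed subspace of a polydisc with coordinates $\xi$. By compactness there are charts $\iota_j\colon V_j\to S\times\B^{d_j}$, $j=1,\dots,p$, and $\varrho\in k$ with $0<|\varrho|<1$, such that the open sets $U_j:=\{|\iota_j|<|\varrho|\}$ cover the closure of $W$.

For nonempty $J\subseteq\{1,\dots,p\}$ put $U_J:=\bigcap_{j\in J}U_j$. As $X$ is separated over $S$, the $\iota_j$ with $j\in J$ give a closed immersion of $\bigcap_{j\in J}V_j$ in $S\times\prod_{j\in J}\B^{d_j}$. Let $Y$ list the coordinates of all $p$ polydiscs, divided by $\varrho$, and let $n:=\sum_jd_j$. In these coordinates, the equations of the closed immersions, the $f_j$, and the functions describing the $W\cap V_j$ are all given by overconvergent series.

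Apply Theorem~\ref{local} to these finitely many series and to $Y_1,\dots,Y_n$. For each geometric point $s$ over $K$ we obtain a deformation $h$ of $\B^n_K$, with skeleton $\Sigma$ of bounded complexity.

Fix $s$ and $I$. Put $A_J:=W_{s,I}\cap U_{J,s}$, regarded as a subset of the polydisc with the coordinates that belong to $J$. Let $E_J\subseteq\B^n_K$ be its preimage under the projection that forgets the other coordinates. Then $E_{J'}\subseteq E_J$ for $J\subseteq J'$, and the projections $E_J\to A_J$ form a map of diagrams.

Each of these projections is a homotopy equivalence. To see this, apply $b\mapsto b_t$, for $t$ from $0$ to $1$, to each forgotten coordinate in turn. This retracts $E_J$ onto a section over $A_J$. The cover of $W_{s,I}$ by the $A_{\{j\}}$ is numerable, being restricted from an open cover of a compact Hausdorff space. Hence
$$W_{s,I}\ \simeq\ \operatorname{hocolim}_JA_J\ \simeq\ \operatorname{hocolim}_JE_J.$$

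Each $E_J$ is defined by a condition of fixed shape on the absolute values of our series, in which only the endpoints of the intervals vary. So $h$ preserves every $E_J$, and the inclusions $E_J\cap\Sigma\to E_J$ are homotopy equivalences. The sets $E_J\cap\Sigma$ are semialgebraic of bounded complexity.

Triangulate $\Sigma$ compatibly with all of them, using a bounded number of simplices. In the barycentric subdivision, let $C_J$ be the full subcomplex on the barycentres that lie in $E_J$. It is a deformation retract of $E_J\cap\Sigma$, and $C_{J'}\subseteq C_J$ for $J\subseteq J'$. Thus $W_{s,I}\simeq\operatorname{hocolim}_JC_J$. This is a finite polyhedron, and up to isomorphism only finitely many diagrams $(C_J)$ occur.
\end{proof}

\subsection*{Subanalytic families}
Images of analytic morphisms need not be semianalytic. Their Betti numbers can still be bounded by descent, as is done over the reals in \cite{GVZ}. Below, $H^q$ is sheaf cohomology.

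\begin{corollary}\label{images}
Let $S$ be compact, let $\psi\colon X'\to X$ be a morphism of partially proper spaces over $S$, and let $W\subseteq X'$ be a compact strictly analytic domain. For each $q$, the dimension of $H^q(\psi(W_s),\Q)$ is bounded as $s$ ranges over the geometric points of $S$.
\end{corollary}
\begin{proof}
Let $W^{[p]}$ be the fibre product of $p+1$ copies of $W$ over $X$. It is a compact domain in a closed subspace of a power of $X'$ over $S$. By Theorem~\ref{final} the Betti numbers of $W^{[p]}_s$ are bounded for each $p$. So it suffices to have the descent spectral sequence
$$E_1^{p,q}=H^q(W_s^{[p]},\Q)\ \Longrightarrow\ H^{p+q}(\psi(W_s),\Q).$$
All spaces here are compact Hausdorff, so by proper base change descent can be checked over each $v\in\psi(W_s)$.

The fibre of $W_s^{[p]}$ over $v$ is the $(p+1)$st power of a nonempty compact strictly $\sH(v)$-analytic space. That space has a point over a finite Galois extension of $\sH(v)$. After this base change the augmented simplicial space of its powers has an extra degeneracy, so it has the cohomology of a point. With coefficients in $\Q$ this property passes to the quotient by the finite Galois group.
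\end{proof}

\end{document}
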